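# The optimal rate of convergence in Wigner's semicircle law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dinh proved a large deviation bound for the number of eigenvalues of a Wigner matrix in an interval, with precision $\sqrt\delta$ at probability $e^{-c\delta n}$. We replace $\sqrt\delta$ by $\delta$ and prove a stronger, Bennett-type tail bound. In particular, under a fourth moment condition the Kolmogorov distance to the semicircle law is $O(n^{-1}\log n)$. We also find the sharp constant, and the exact order of this distance for every real entry law of finite variance.

## 1. Introduction

Let $H=(\xi_{ij})$ be an $n\times n$ Hermitian matrix, $n\ge2$. Its entries on and above the diagonal are independent and centred, and $\mathbb E|\xi_{ij}|^2=1$ for $i\ne j$. Let $\mu_W$ be the empirical spectral distribution of $W=H/\sqrt n$, let $\mu_{sc}$ be the semicircle law, and put
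$$\Delta_n=n\sup_x|\mu_W(x,\infty)-\mu_{sc}(x,\infty)|.$$

### Previous results

Dinh [D, Theorem 1.3] proved that if $\mathbb E\xi_{ii}^2\le\alpha$ and $\mathbb E|\xi_{ij}|^4\le\beta$ for $i\ne j$, then, with $I$ ranging over intervals,
$$\mathbb P\Big(\sup_I|\mu_W(I)-\mu_{sc}(I)|>\sqrt\delta\Big)\le An^Ae^{\alpha+\beta/2}e^{-\delta n/A}.\tag{1.1}$$
This gives $\Delta_n=O(\sqrt{n\log n})$. The strongest other results I know are the following.

- Götze, Naumov, Tikhomirov and Timushev [GNTT] proved $\Delta_n=O(\log^2n)$ with $4+\varepsilon$ moments.
- Götze, Naumov and Tikhomirov [GNT] proved $\Delta_n=O(\log^{12}n)$ with four moments, with probability $1-n^{-Q}$. They conjectured that the power of the logarithm can be reduced to $1$, or even to $1/2$.
- Bourgade, Lopatto and Zeitouni [BLZ] obtained the order $\log n$ with its sharp constant, in the bulk and for entries with stretched exponential tails. For the GUE the constant was found by Claeys, Fahs, Lambert and Webb [CFLW].
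- Tao and Vu [TV] proved tail bounds $n^{O(1)}e^{-ct^c}$ under stretched exponential tails and moment matching.
- With $2+\varepsilon$ moments, Aggarwal [A] proved a local law with an error term $n^{-c\varepsilon}$.

### New results

Let $\Lambda\ge1$ be any number such that
$$\mathbb E\xi_{ii}^2\le\Lambda,\qquad \mathbb E\min\big(|\xi_{ij}|^4,\;n|\xi_{ij}|^2\big)\le\Lambda\quad(i\ne j).\tag{1.2}$$

**Theorem 1.** There are universal constants $C_0,c>0$ such that, for all $t\ge C_0(\log n+\Lambda)$,
$$\mathbb P(\Delta_n>t)\le\exp\Big(-c\min\Big\{\frac{t^2}{\log n},\;t\log\frac t\Lambda\Big\}\Big).$$
In particular, $\mathbb E\Delta_n\le C(\log n+\Lambda)$.

After decreasing $c$ so that $cC_0\le1/2$, we get $\mathbb P(\Delta_n>t)\le\sqrt n\,e^{\Lambda/2-ct}$ for all $t>0$. Under Dinh's hypotheses we may take $\Lambda=\alpha+\beta$. Thus **(1.1) holds with $\delta$ in place of $\sqrt\delta$**:
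$$\mathbb P\Big(\sup_I|\mu_W(I)-\mu_{sc}(I)|>\delta\Big)\le\sqrt n\,e^{(\alpha+\beta)/2}e^{-c\delta n/2}.$$

The next two theorems concern any sequence of matrices with $n\to\infty$. We assume that either $H$ is real (put $\kappa=2$), or $\mathbb E\xi_{ij}^2=0$ for all $i\neq j$ (put $\kappa=1$).

**Theorem 2.** If $\Lambda=o(\log n)$, in particular if the fourth moments are bounded, then
$$\frac{\Delta_n}{\log n}\longrightarrow\frac{\sqrt\kappa}{\pi}\quad\text{in }L^1.$$

**Theorem 3.** Suppose that the diagonal variances are bounded and that the entries above the diagonal are copies of a variable $\xi$, whose law may depend on $n$. Put $\Lambda_n=\mathbb E\min(|\xi|^4,n|\xi|^2)$. If $\Lambda_n=o(n)$, then
$$\mathbb E\Delta_n\asymp\log n+\Lambda_n .$$

The condition $\Lambda_n=o(n)$ is automatic when the law of $\xi$ is fixed. Here are two examples.

- If $\mathbb P(|\xi|>x)\asymp x^{-a}$ with $2<a<4$, the expected Kolmogorov distance has exact order $n^{1-a/2}$.
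- Let $\mathsf A$ be the adjacency matrix of $G(n,p)$, with $p\le1/2$ and $np\to\infty$. Then $(\mathsf A+pI)/\sqrt{np(1-p)}$ is a rank one perturbation of a matrix $W$ with $\Lambda_n\asymp1/p$. Its expected Kolmogorov distance to $\mu_{sc}$ has exact order $\frac{\log n}n+\frac1{np}$.

**The term $t\log(t/\Lambda)$ is optimal.** Take random signs off the diagonal. Let $\xi_{ii}=\pm6\sqrt n$ with probability $\Lambda/(72n)$ each, and $\xi_{ii}=0$ otherwise. For large $n$, the off-diagonal part has norm at most $3\sqrt n$ with probability at least $1/2$. If in addition $m$ diagonal entries equal $6\sqrt n$, interlacing gives $m$ eigenvalues of $W$ in $[3,\infty)$. Hence, for $2\Lambda\le m\le n$,
$$\mathbb P(\Delta_n\ge m)\ge\tfrac12\Big(\frac{\Lambda}{72m}\Big)^me^{-\Lambda}\ge e^{-Cm\log(m/\Lambda)}.$$

### Method

We reveal $H$ one row and column at a time, and move the spectral parameter along a characteristic of this process. The *argument* of the determinant then has bounded increments, whatever the tails of the entries, and its linear drift cancels.

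The method of characteristics goes back to Pastur; see [SW], and [HK] for a flow with jumps. Martingales along the minor process are used in [BCEHK]. Lemma 1(a) is a smoothing inequality in the style of Bai [B], and Section 5.3 uses Lindeberg's method with a soft maximum, as in [C]. No local law is assumed.

Throughout, $C$ and $c$ are universal unless stated otherwise, arguments are principal values, and $\psi(x)=\min(|x|,|x|^2)$. Note that $\psi(x+y)\le4\psi(x)+4\psi(y)$.

## 2. Deterministic estimates

For $0\le k\le n$, let $H_k$ be the upper left $k\times k$ block of $H$. Let $\sigma_k$ be the measure of mass $k$ with density $\frac1{2\pi}\sqrt{(4k-x^2)_+}$. Each $z$ with $\eta=\operatorname{Im}z>0$ has a unique representation
$$z=1/g+kg,\qquad k|g|^2<1,\qquad\operatorname{Im}g<0.$$
Write $g=g_k(z)$ and $w=1/g$. The standard semicircle formulas are
$$\int\frac{d\sigma_k(x)}{z-x}=kg,\qquad\int\log(z-x)\,d\sigma_k(x)=k\log w+\frac{k^2g^2}2.\tag{2.1}$$
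Define
$$X_k(z)=\sum_i\arg(z-\lambda_i(H_k))-\int\arg(z-x)\,d\sigma_k(x),\qquad U_k(z)=\operatorname{Tr}(z-H_k)^{-1}-kg.$$
The function $X_k$ is the Poisson integral of
$$h_k(x)=\pi\big(\#\{i:\lambda_i(H_k)>x\}-\sigma_k(x,\infty)\big).$$
Put $D_k=\sup|h_k|$, so that $D_n=\pi\Delta_n$. Then
$$|X_k|\le D_k,\qquad|U_k|=|\nabla X_k|\le CD_k/\eta,\qquad|\nabla^3X_k|\le CD_k/\eta^3.\tag{2.2}$$

Fix $N$ with $\max(4,\Lambda)\le N\le n$, and set
$$\nu_k(z)=\eta\operatorname{Im}w=\eta^2+\int\frac{\eta^2\,d\sigma_k(x)}{|z-x|^2},\qquad\Omega_k=\{z:\nu_k(z)\ge N\}.$$
Since $\nu_k\le\eta(\eta+\sqrt n)$, we have $\eta\ge n^{-1/2}$ on $\Omega_k$.

Let $R=10n^2$. Choose an $n^{-2}$-net $\mathcal N_k$ of $\Omega_k\cap\{|z|\le2R\}$, contained in that set, with at most $Cn^8$ points. As $|U_k|\le2n/\eta$, passing to a nearest net point changes $X_k$ by at most $2$.

**Lemma 1.**

(a) For $b\ge4$, we have $(1-2/b)D_k\le\sup_{\Omega_k}|X_k|+Cb^2N$.

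(b) Let $z\in\Omega_k$ and $L>0$. Suppose $|X_k(z')-X_k(z)|\le L$ for all $z'\in\Omega_k$ with $|z'-z|\le\eta/2$. If $D\ge\max(L,D_k)$, then $\eta|U_k(z)|\le CL^{2/3}D^{1/3}$.

(c) $\sup\{|X_k(z)|:z\in\Omega_k,\ |z|\ge R\}\le\max\{|X_k(z)|:z\in\mathcal N_k,\ |z|\ge R-1\}+C$.

*Proof.* (a) Given $x_0$, choose $\eta$ so that $z=x_0+(\mathrm i-b)\eta$ has $\nu_k(z)=N$. The interval $I=[x_0-2b\eta,x_0]$ satisfies $\sigma_k(I)\le(1+b^2)N$, and $h_k\ge h_k(x_0)-\pi\sigma_k(I)$ on $I$. Its harmonic measure from $z$ is at least $1-1/b$. Hence
$$X_k(z)\ge h_k(x_0)-2D_k/b-Cb^2N.$$
To bound $-h_k(x_0)$, use an interval to the right of $x_0$.

(b) The derivative $w'=1/(1-kg^2)$ has positive real part, and Schwarz–Pick gives $\eta|w'|\le\operatorname{Im}w$. Therefore
$$(\partial_\eta\pm\partial_x)\nu_k=\operatorname{Im}w+\eta\operatorname{Re}w'\pm\eta\operatorname{Im}w'\ge0.$$
So the rays from $z$ in the two orthogonal directions $v=(\pm1+\mathrm i)/\sqrt2$ stay in $\Omega_k$. For $\varphi(t)=X_k(z+tv)-X_k(z)$, (2.2) gives
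$$\varphi'(0)=\frac{4\varphi(h)-\varphi(2h)}{2h}+O(h^2D/\eta^3).$$
Take $h=\frac\eta4(L/D)^{1/3}$.

(c) By the maximum principle for bounded harmonic functions, it suffices to consider finite boundary points $z=x+\mathrm i\eta$ of the region. The net covers those with $|z|\le2R$. The others satisfy $\nu_k(z)=N$, hence $|x|\ge R$ and $N/\eta^2=1+O(n/R^2)$. For them, $X_k(z)=X_k(x+\mathrm i\sqrt N)+O(1)$.

For $x\ge R$, the integral in $X_k(x+\mathrm i\sqrt N)$ is $O(1)$, while the sum is nonnegative and decreasing in $x$. So $|X_k(z)|\le|X_k(R+\mathrm i\sqrt N)|+C$, and the point $R+\mathrm i\sqrt N$ is covered by the net. For $x\le-R$, use $\pi-\arg$ in place of $\arg$. ∎

## 3. Estimates along one characteristic

Fix $1\le k\le n$ and $z\in\Omega_k$. Write $g=g_k(z)=T^{-1/2}e^{-\mathrm i\theta}$ and $s=\sin\theta$. For $0\le j\le k$, put
$$z_j=1/g+jg,\qquad r_j=T-j,\qquad\eta_j=\operatorname{Im}z_j=s|g|r_j,\qquad\epsilon_j=\frac{|g|}{\eta_j}=\frac1{sr_j}.$$
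Then $g_j(z_j)=g$ and $\nu_j:=\nu_j(z_j)=s^2r_j\ge N$. In particular $z_j\in\Omega_j$, and
$$\epsilon_j\le\frac14,\qquad\sum_{j=1}^k\epsilon_j^2\le\frac2N,\qquad\sum_{j=1}^k\frac1{r_j}\le C\log n.\tag{3.1}$$

At step $j\ge1$, let $\mathbb E'$ denote expectation conditional on $H_{j-1}$, and put
$$G=G_j=(z_j-H_{j-1})^{-1},\qquad G'=(z_{j-1}-H_{j-1})^{-1},\qquad a=(\xi_{ij})_{i<j},$$
$$u_j=g(\operatorname{Tr}G-jg),\qquad\zeta_j=g(\xi_{jj}+a^*Ga-\operatorname{Tr}G),\qquad q=z_j-\xi_{jj}-a^*Ga.$$
Thus $gq=1-u_j-\zeta_j$ and $G'-G=gGG'$. The matrices $G,G'$ are normal and commute, and their corresponding eigenvalues have moduli within a factor $4/3$ of each other.

With $U=U_{j-1}(z_{j-1})$, we have $u_j=gU-g^2-g^2\operatorname{Tr}GG'$. The identity $\|G'\|_{HS}^2=|\operatorname{Im}\operatorname{Tr}G'|/\eta_{j-1}$ bounds the last term by $2\epsilon_j(1+|gU|)$. Since $|g|^2\le\epsilon_j$,
$$|u_j|\le\epsilon_j\big(2\eta_{j-1}|U_{j-1}(z_{j-1})|+3\big).\tag{3.2}$$

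Call step $j$ **good** if $|u_l|\le N\epsilon_l/4$ for all $l\le j$. This event depends only on $H_{j-1}$. Call $z$ good if step $k$ is good. At a good step,
$$|u_j|\le\frac14\sqrt{\frac N{r_j}}\le\frac14,\qquad v_j:=|g|^2\|G\|_{HS}^2\le\frac j{Tr_j}+\epsilon_j|u_j|\le\frac2{r_j}.\tag{3.3}$$
Define
$$f_j=\arg(1-u_j-\zeta_j)-\arg(1-u_j)$$
at good steps, and $f_j=0$ otherwise. Put $M(z)=\sum_{j\le k}f_j$. Always $|f_j|\le2\pi$.

**Lemma 2.** If $z$ is good, then
$$X_k(z)=M(z)+\frac12\operatorname{Im}\sum_{j\le k}g^2\operatorname{Tr}G_j^2+O\Big(1+\sum_{j\le k}|u_j|^2\Big).$$
The middle term is $O(\log n)$.

*Proof.* The difference $X_j(z_j)-X_{j-1}(z_{j-1})$ has three parts.

First, moving from $z_{j-1}$ to $z_j$ changes the sum over the eigenvalues of $H_{j-1}$ by
$$-\operatorname{Im}\operatorname{Tr}\log(1-gG)=\operatorname{Im}\big(g\operatorname{Tr}G+\tfrac12g^2\operatorname{Tr}G^2\big)+O(\epsilon_jv_j).$$

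Second, adding row and column $j$ changes the sum by $\arg q\in(0,\pi)$. Indeed, Schur's formula gives this modulo $2\pi$. Both sides are continuous in the spectral parameter and tend to $\pi/2$ at $\mathrm i\infty$.

Third, by (2.1), the integral against the semicircle measure increases by $\theta+(j-\frac12)\operatorname{Im}g^2$.

Since $\arg q-\theta=\arg(gq)$, the total is
$$f_j+\arg(1-u_j)+\operatorname{Im}u_j+\tfrac12\operatorname{Im}(g^2\operatorname{Tr}G^2)+O(|g|^2+\epsilon_jv_j).$$
Sum over $j$, using (3.1), (3.3) and $k|g|^2<1$. ∎

Put
$$Y_j=\sum_{i<j}|G_{ii}|^2,\qquad p_j=\Lambda\Big(\frac{1+Y_j}k+r_j^{-3/2}\Big),\qquad Q^0=g\sum_{i\ne l}\bar a_iG_{il}a_l.$$

**Lemma 3.** At a good step we can write $\zeta_j=Q+S$, where $\mathbb E'Q=\mathbb E'S=0$ and
$$\mathbb E'|Q^0|^2+\mathbb E'|Q|^2\le C/r_j,\qquad\mathbb E'|Q^0-Q|^2+\mathbb E'|Q|^3+\mathbb E'\psi(S)\le Cp_j.$$
Consequently,
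$$|\mathbb E'f_j|+\mathbb E'f_j^2\le C(1/r_j+p_j),\qquad\mathbb E'|f_j|^3\le Cp_j.\tag{3.4}$$

*Proof.* By (1.2),
$$\mathbb E|a_i|^4\mathbf 1_{|a_i|^2\le k}\le\Lambda,\qquad \mathbb E|a_i|^2\mathbf 1_{|a_i|^2>k}\le\Lambda/k.$$
Let $a_i'$ be the centred version of $a_i\mathbf 1_{|a_i|^2\le k}$, and let $a''=a-a'$. Then
$$\mathbb E|a_i'|^2\le1,\qquad\mathbb E|a_i'|^4\le16\Lambda,\qquad\mathbb E|a_i''|^2\le\Lambda/k.$$
Set $Q=g\sum_{i\ne l}\bar a_i'G_{il}a_l'$. Terms indexed by different unordered pairs are orthogonal. This gives $\mathbb E'|Q^0|^2,\mathbb E'|Q|^2\le2v_j$ and $\mathbb E'|Q^0-Q|^2\le Cv_j\Lambda/k$.

For martingale differences $d_i$, the Burkholder and Minkowski inequalities give
$$\Big\|\sum d_i\Big\|_{L^4}^2\le C\sum\|d_i\|_{L^4}^2.\tag{3.5}$$
Applying this twice to each triangular half of $Q$ gives $(\mathbb E'|Q|^4)^{1/2}\le C\Lambda v_j$. By Cauchy–Schwarz, $\mathbb E'|Q|^3\le C\Lambda v_j^{3/2}$.

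The remainder is
$$S=(Q^0-Q)+g\xi_{jj}+g\sum_iG_{ii}(|a_i|^2-1).$$
Here $\mathbb E|g\xi_{jj}|^2\le\Lambda/k$. In the last sum, split $|a_i|^2$ at the level $k$ and centre both parts. The bounded part has second moment at most $\Lambda Y_j/k$. The other part has first absolute moment at most $2\Lambda\sqrt{Y_j}/k$. Hence $\mathbb E'\psi(S)\le Cp_j$.

Finally, Taylor expansion for $|\zeta_j|\le1/2$, and boundedness of $f_j$ otherwise, give
$$|f_j|\le C\min(1,|\zeta_j|),\qquad\Big|f_j+\operatorname{Im}\frac{\zeta_j}{1-u_j}\Big|\le C\psi(\zeta_j).$$
These imply (3.4). ∎

Bounding $Y_j$ by $\|G\|_{HS}^2$ would only give $\sum p_j\le C\Lambda\log n$. The next lemma removes the logarithm. Put $\omega_j=1/k+r_k^{1/2}r_j^{-3/2}$, so that $\sum_{j\le k}\omega_j\le4$.

**Lemma 4.** Let $\tau\ge N$. With probability at least $1-ne^{-\tau}$, every good step satisfies $p_j\le C(\tau/N)\Lambda\omega_j$.

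*Proof.* By (3.3), $Y_j\le2T/r_j$. This suffices if $T>2k$, so assume $T\le2k$. Then $p_j\le C\Lambda/r_j$.

Fix a good step and write
$$\eta=\eta_j,\qquad\rho=\sqrt{N/r_j}\le s,\qquad\chi=1-gq=u_j+\zeta_j,\qquad m=s+\min(1,|\chi|).$$
By (3.3) and Lemma 3, $\mathbb E'\psi(\chi)\le C\rho^2$. Hence $\mathbb E'|\chi|\le C\rho$, and
$$\mathbb E'm^2\le Cs^2,\qquad\mathbb E'(m|\chi|)\le Cs\rho.\tag{3.6}$$
Since $\arg q=\theta+\arg(1-\chi)$, we also have
$$\frac{\eta(1+\|Ga\|^2)}{|q|}=\frac{\operatorname{Im}q}{|q|}\le Cm,\qquad\eta|g|\,\|G\|_{HS}^2\le2s.\tag{3.7}$$

Let $x_j$ be the diagonal of $(z_j-H_j)^{-1}$. By Schur's formula, $x_j=(x_{j-1}+y,\,1/q)$, where $y$ is the diagonal of $Gaa^*G/q-gGG'$. The $\ell^1$ norm of a diagonal is at most the trace norm, so (3.7) gives
$$\eta\|y\|_1+\eta/|q|\le Cm\le C.\tag{3.8}$$
Using $1/q=g+\chi/q$ and $G'=G+gGG'$, write $y=y_1+y_2+y_3$, where the three terms are the diagonals of
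$$gG(a'a'^*-I)G,\qquad gG(a''a^*+a'a''^*)G,\qquad\frac\chi qGaa^*G-g^2G^2G'.$$
Then $\mathbb E'(y_1+y_2)=0$. From (3.5), Cauchy–Schwarz and (3.6)–(3.7),
$$\eta^2\mathbb E'\|y_1\|_2^2\le C\Lambda\eta^2|g|^2\sum_i(GG^*)_{ii}^2\le C\Lambda v_j\le Cs\rho,$$
$$\eta\,\mathbb E'\|y_2\|_1\le2\eta|g|\sqrt{\Lambda/k}\,\|G\|_{HS}^2\le Cs\rho,$$
$$\eta\,\mathbb E'\|y_3\|_1\le C\,\mathbb E'(m|\chi|)+v_j\le Cs\rho.$$

If nonnegative numbers satisfy $b\le C$ and $b\le b_1+b_2$, then $b^2\le4b_1^2+2Cb_2$. Apply this to $\eta\|y\|_2\le\eta\|y_1\|_2+\eta\|y_2+y_3\|_1$ and to $\eta/|q|\le\eta|g|+Cm|\chi|$. We obtain
$$\eta^2\,\mathbb E'\big(\|y\|_2^2+|q|^{-2}\big)\le4\eta^2|g|^2+Cs\rho.$$
Now set
$$d_j=\|x_j\|_2^2-\|x_{j-1}\|_2^2=2\operatorname{Re}\langle x_{j-1},y\rangle+\|y\|_2^2+|q|^{-2}.$$
Since $\|x_{j-1}\|_\infty\le1/\eta$, the preceding bounds give
$$|d_j|\le\frac C{\eta_j^2},\qquad\mathbb E'd_j^2\le\frac{Cs^2}{\eta_j^4},\qquad\mathbb E'd_j\le4|g|^2+\frac{Cs\sqrt{N/r_j}}{\eta_j^2}.$$

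Fix $j$ and consider $\eta_j^2\sum d_l$, summed over the good steps $l<j$. Use $\eta_j/\eta_l=r_j/r_l$. The predictable part of this sum is at most $4\eta_j^2+C\sqrt{N\nu_j}$. Its martingale part has increments bounded by $C$ and predictable variance at most $Cs^2\sum_{l<j}(r_j/r_l)^4\le C\nu_j$.

By Freedman's inequality [F], a martingale with increments bounded by $C$ and predictable variance at most $V$ exceeds $C'(\sqrt{V\tau}+\tau)$ with probability at most $e^{-\tau}$. So, outside an event of that probability, if $j$ is good then
$$\|x_{j-1}\|_2^2\le4+C\eta_j^{-2}\big(\sqrt{\tau\nu_j}+\tau\big)\le C(\tau/N)k\omega_j.$$
Here we used $\eta_j^{-2}=T/(r_j\nu_j)$ and $N/\nu_j\le r_k/r_j$.

Finally,
$$Y_j\le2\|x_{j-1}\|_2^2+2\|gGG'\|_{HS}^2\le2\|x_{j-1}\|_2^2+Ck/r_j^2.$$
A union bound over $j$ finishes the proof. ∎

## 4. Proof of Theorem 1

We prove the bound for $\max_{k\le n}D_k$ in place of $\Delta_n$, which is stronger. We may assume $t\le\pi n$.

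By Lemma 1(a), there is a constant $C_1\ge\pi$ such that $\sup_{\Omega_k}|X_k|\le N$ implies $D_k\le C_1N$. Put $N=t/C_1$ and $L=N/K$. We choose the large constant $K$ first, and $C_0$ afterwards.

**The stochastic term.** Let $\gamma\ge1$. From (3.4) and
$$e^x\le1+x+x^2/2+|x|^3e^{|x|},\tag{4.1}$$
we get at good steps
$$\mathbb E'e^{\pm\gamma f_j}\le\exp\big(C\gamma^2/r_j+e^{C\gamma}p_j\big).$$
Lemma 4 with $\tau=\gamma N$ bounds the sum of the $p_j$ over good steps by $C\gamma\Lambda$, except with probability $ne^{-\gamma N}$. Markov's inequality for the exponential supermartingale therefore gives
$$\mathbb P(|M(z)|>L/2)\le2\exp\big(-\gamma L/2+C_2\gamma^2\log n+e^{C_2\gamma}\Lambda\big)+ne^{-\gamma N}.$$
Choose
$$\gamma=\min\Big\{\frac L{8C_2\log n},\;\frac1{C_2}\log\frac L{8\Lambda}\Big\},$$
which is at least $1$ if $C_0$ is large. The probability is then at most $(n+2)e^{-\gamma L/4}$. So for large $C_0$, with probability at least $1-e^{-\gamma L/8}$,
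$$|M(z)|\le L/2\quad\text{for all }k\le n\text{ and }z\in\mathcal N_k.\tag{4.2}$$
Moreover, $\gamma L\ge c\min\{t^2/\log n,\ t\log(t/\Lambda)\}$.

**The induction.** Assuming (4.2), we show that $\sup_{\Omega_k}|X_k|\le L$ for all $k$. This is trivial for $k=0$.

Suppose it holds for all $j<k$. Then $D_j\le C_1KL$, and Lemma 1(b) gives $\eta|U_j|\le CK^{1/3}L$ on $\Omega_j$. By (3.2), on every characteristic ending in $\Omega_k$,
$$|u_j|\le CK^{1/3}L\epsilon_j\qquad(j\le k).$$
For large $K$ this is at most $N\epsilon_j/4$, so every $z\in\Omega_k$ is good. Also $\sum|u_j|^2\le CK^{-1/3}L$ by (3.1). Lemmas 2 and 1(c) now give
$$\sup_{\Omega_k}|X_k|\le L/2+CK^{-1/3}L+C\log n\le L.$$
This closes the induction, and $D_k\le C_1N=t$ for all $k$. ∎

## 5. Proof of Theorem 2

We must show that $D_n/\log n\to\sqrt\kappa$ in $L^1$. Fix $A>0$ and take $N=A\log n$. Let $\mathcal P_k\subset\Omega_k$ be deterministic sets of at most $Cn^8$ points, specified below. The symbols $O$ and $o$ may now depend on $A$, but are uniform in $k$ and in the points.

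Let $\mathcal E$ be the event that

- $\max_kD_k\le C_3\log n$, and
- the conclusion of Lemma 4 holds with $\tau=(A+13)\log n$ for all $k$ and all $z\in\mathcal P_k$.

For a large universal $C_3$, Section 4 and Lemma 4 give $\mathbb P(\mathcal E^c)=O(n^{-2})$. On $\mathcal E$, (2.2) and (3.2) give
$$|u_j|\le C\epsilon_j\log n,\tag{5.1}$$
with $C$ universal.

### 5.1. Means and covariances

Take $z,\tilde z\in\mathcal P_k$, and mark the quantities belonging to $\tilde z$ with a tilde. Put
$$\phi_j(x)=\frac{jx^2}{1-jx},\qquad b_j=p_j+\tilde p_j+(\epsilon_j^2+\tilde\epsilon_j^2)\log n.$$
Write $\approx$ for equality up to $O\big(b_j+\sqrt{b_j(1/r_j+1/\tilde r_j)}\big)$. On $\mathcal E$, if both points are good, then $\sum b_j=O(\Lambda)$. By Cauchy–Schwarz, these errors then sum to $O(\Lambda+\sqrt{\Lambda\log n})=o(\log n)$.

**Lemma 5.** On $\mathcal E$, at a step that is good for both points,
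$$g^2\operatorname{Tr}G^2\approx\phi_j(g^2),\qquad\mathbb E'f_j\approx-\frac\kappa2\operatorname{Im}\phi_j(g^2),\qquad\mathbb E'|f_j|^3\approx0,$$
$$\mathbb E'f_j\tilde f_j\approx\frac\kappa2\operatorname{Re}\big(\phi_j(g\bar{\tilde g})-\phi_j(g\tilde g)\big).$$

*Proof.* The function $x\mapsto(z_j-x)^{-1}(\tilde z_j-x)^{-1}$ has total variation at most $C/(\eta_j\tilde\eta_j)$. By (2.1) and partial fractions, its $\sigma_j$-integral is $jg\tilde g/(1-jg\tilde g)$. The counting function of $H_{j-1}$ differs from that of $\sigma_j$ by at most $D_{j-1}+1$. Integration by parts gives
$$g\tilde g\operatorname{Tr}G\tilde G=\phi_j(g\tilde g)+O(\epsilon_j\tilde\epsilon_j\log n).$$
Pairing indices, we obtain
$$\mathbb E'Q^0\tilde Q^0=\kappa g\tilde g\Big(\operatorname{Tr}G\tilde G-\sum_iG_{ii}\tilde G_{ii}\Big)=\kappa\phi_j(g\tilde g)+O(b_j).$$
The same computation at the conjugate of $\tilde z_j$ gives $\mathbb E'Q^0\overline{\tilde Q^0}=\kappa\phi_j(g\bar{\tilde g})+O(b_j)$.

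To pass to $f_j$, put $\Xi=\psi(S)+|Q|^3+|u_j||Q|^2$. Then
$$|f_j+\operatorname{Im}Q|^2\le C\Xi,\qquad\Big|f_j+\operatorname{Im}\Big(\frac{\zeta_j}{1-u_j}+\frac{Q^2}2\Big)\Big|\le C\big(\Xi+|Q|\sqrt{\psi(S)}\big).$$
If $|Q|,|S|\le1/4$, these follow from Taylor's formula. Otherwise both left sides are at most $C(1+|S|+|Q|^2)\le C\Xi$.

By Lemma 3 and (5.1), $\mathbb E'\Xi+\mathbb E'|Q-Q^0|^2\le Cb_j$. The claims follow from Cauchy–Schwarz, (3.4), and the identity $\operatorname{Im}x\operatorname{Im}y=\frac12\operatorname{Re}(x\bar y-xy)$. ∎

For $1/|x|\ge k+1$, comparing $\phi_j(x)=(1/x-j)^{-1}-x$ with an integral gives
$$\sum_{j\le k}\phi_j(x)=-\log(1-kx)+O(1).\tag{5.2}$$
The imaginary part of the right side is bounded. Hence on $\mathcal E$, for good points, Lemmas 2 and 5 give
$$X_k(z)=M(z)+O\Big(\sum|u_j|^2\Big)+o(\log n),\tag{5.3}$$
$$\Big|\sum\mathbb E'f_j\Big|+\sum\mathbb E'|f_j|^3=o(\log n),\qquad\sum\mathbb E'f_j\tilde f_j=\frac\kappa2\Gamma(z,\tilde z)+o(\log n),\tag{5.4}$$
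where
$$\Gamma(z,\tilde z)=\log\Big|\frac{1-kg\tilde g}{1-kg\bar{\tilde g}}\Big|.$$
The symmetric kernel $\Gamma$ has three properties.

1. Always $\Gamma(z,z)\le\log(2T/r_k)\le\log n+C$.
2. If $|z|\ge3\sqrt n$, then $k|g|^2\le1/4$, so $\Gamma(z,z)\le C$.
3. If $|z-\tilde z|\le\frac34\operatorname{Im}z$, then $\Gamma(z,z)+\Gamma(\tilde z,\tilde z)-2\Gamma(z,\tilde z)\le C$.

For the third, note that in each variable $\Gamma$ is the real part of a holomorphic function with bounded imaginary part. Its gradient is therefore at most $C/\eta$.

### 5.2. Upper bound

A dyadic decomposition of $\{|x|\le4\sqrt n,\ n^{-1/2}\le\eta\le4\sqrt n\}$ gives a set $\mathcal W\subset\Omega_n$ of $O(n)$ points whose discs of radius $\operatorname{Im}z/2$ cover $\Omega_n\cap\{|z|\le4\sqrt n\}$. Take $\mathcal P_k=\mathcal N_k$ for $k<n$, and $\mathcal P_n=\mathcal N_n\cup\mathcal W$.

For fixed $\gamma,x>0$, the exponential supermartingale from (4.1), together with (5.4), gives
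$$\mathbb P\big(\mathcal E,\ z\text{ good},\ |M(z)|>x\log n\big)\le2\exp\Big(-\gamma x\log n+\frac{\kappa\gamma^2}4\Gamma(z,z)+o(\log n)\Big).$$
For two good points, the same bound holds for $M(z)-M(\tilde z)$, with the expression in property 3 replacing $\Gamma(z,z)$.

Fix $\delta>0$, small in terms of $A$. By union bounds, with probability $1-o(1)$ the event $\mathcal E$ holds and, for all $k$, all good points of $\mathcal P_k$ satisfy:

(i) $|M(z)|\le\frac\delta8\log n$ if $|z|\ge3\sqrt n$;

(ii) $|M(z)-M(\tilde z)|\le\frac\delta8\log n$ if $|z-\tilde z|\le\frac34\operatorname{Im}z$;

(iii) $|M(z)|\le(\sqrt\kappa+\delta)\log n$ if $k=n$ and $z\in\mathcal W$.

For (i) and (ii), take $\gamma$ large. For (iii), take $\gamma=2x/\kappa$ and use $|\mathcal W|=O(n)$.

On this event we prove by induction on $k$ that
$$|X_k(z)-X_k(z')|\le\delta\log n\quad\text{for }z,z'\in\Omega_k\text{ with }|z-z'|\le\operatorname{Im}z/2.\tag{5.5}$$
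This is trivial for $k=0$. Assume it before time $k$. Lemma 1(b) and (3.2) give $|u_j|\le C\delta^{2/3}\epsilon_j\log n$ for $j\le k$. So for small $\delta$ all points of $\Omega_k$ are good, and $\sum|u_j|^2\le C\delta^{4/3}A^{-1}\log n$. By (5.3),
$$|X_k-M|\le\tfrac\delta8\log n\quad\text{on }\mathcal P_k.$$
Now (ii) proves (5.5) for $|z|\le8\sqrt n$. Also, (i) and Lemma 1(c) give
$$|X_k|\le\tfrac\delta4\log n+C\quad\text{on }\Omega_k\cap\{|z|\ge4\sqrt n\},\tag{5.6}$$
which proves (5.5) for $|z|>8\sqrt n$. The induction is complete.

At $k=n$, (iii), (5.5) and (5.6) give $\sup_{\Omega_n}|X_n|\le(\sqrt\kappa+3\delta)\log n$. By Lemma 1(a), with probability $1-o(1)$,
$$(1-2/b)D_n\le(\sqrt\kappa+3\delta+Cb^2A)\log n.$$
Choose $b$ large, then $A$ small, then $\delta$ small. Thus $(D_n/\log n-\sqrt\kappa)_+\to0$ in probability. Theorem 1 gives uniform integrability, so this convergence also holds in $L^1$.

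### 5.3. Lower bound

It remains to show that $\liminf\mathbb ED_n/\log n\ge\sqrt\kappa$. We use the following consequence of [DRZ, Theorem 1.2].

> A centred Gaussian vector indexed by $1,\dots,J$, with covariances $\log\frac J{1+|l-l'|}+O(1)$, has expected maximum $(\sqrt2+o(1))\log J$.

Take $k=n$, $T=n+\log^2n$ and $J=\lfloor n/\log^2n\rfloor$. Let $\mathcal P_n$ consist of the points with $\theta_l=\pi/4+l/J$, $1\le l\le J$, and let the other sets $\mathcal P_k$ be empty. These points have $s^2\ge1/2$, so they lie in $\Omega_n$ for large $n$.

This time choose $A$ large. By (5.1), all these points are good on $\mathcal E$. For any two of them, $b_j=O(\Lambda\omega_j)$ on $\mathcal E$. Also $\operatorname{Re}(g\tilde g)\le0$, so $|\phi_j(g\tilde g)|\le1/n$.

Regard $f_j$ as a vector in $\mathbb R^J$. Let $Z_1,\dots,Z_n$ be independent centred Gaussian vectors, independent of $H$, with covariance matrices
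$$\Sigma_j(l,l')=\frac\kappa2\operatorname{Re}\phi_j\big(e^{-\mathrm i(\theta_l-\theta_{l'})}/T\big).$$
These are positive semidefinite because $\phi_j$ has nonnegative Taylor coefficients. By (5.2), $\sum_jZ_j$ has covariances $\frac\kappa2\log\frac J{1+|l-l'|}+O(1)$. Its expected maximum is therefore $(\sqrt\kappa+o(1))\log n$. Since $\Sigma_j(l,l)\le1/r_j$,
$$\sum_j\mathbb E\|Z_j\|_\infty^3\le C\sum_j(\log n/r_j)^{3/2}=o(\log n).\tag{5.7}$$

Fix $\gamma>0$ and set $F(x)=\gamma^{-1}\log\sum_le^{\gamma x_l}$. Then $0\le F(x)-\max_lx_l\le\gamma^{-1}\log n$. The derivatives $\pi_l=\partial_lF$ form a probability vector, and $\sum_{l,l'}|\partial_l\partial_{l'}F|\le2\gamma$.

The third derivative of $F$ in a direction $y$ is at most $C\gamma^2\sum_l\pi_l|y_l|^3$ in absolute value. If $\|y\|_\infty\le2\pi$, then $\pi_l(x+ty)\le e^{4\pi\gamma}\pi_l(x)$ for $0\le t\le1$. For such $y$, the second order Taylor remainder at $x$ is therefore at most $C_\gamma\sum_l\pi_l(x)|y_l|^3$.

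Replace $f_j$ by $Z_j$ one index at a time. Expand at $x=\sum_{i<j}f_i+\sum_{i>j}Z_i$, and condition on $H_{j-1}$ and $(Z_i)_{i>j}$. This bounds $|\mathbb EF(\sum f_j)-\mathbb EF(\sum Z_j)|$ by
$$C_\gamma\sum_j\mathbb E\Big[\max_l|\mathbb E'f_{j,l}|+\max_{l,l'}|\mathbb E'f_{j,l}f_{j,l'}-\Sigma_j(l,l')|+\max_l\mathbb E'|f_{j,l}|^3+\|Z_j\|_\infty^3\Big].$$
On $\mathcal E$, Lemma 5 bounds the three maxima by $O\big(1/n+\Lambda\omega_j+\sqrt{\Lambda\omega_j/r_j}\big)$. Off $\mathcal E$ they are $O(1)$. With (5.7), the total is $o(\log n)$. Therefore
$$\mathbb E\max_{z\in\mathcal P_n}M(z)\ge\big(\sqrt\kappa-1/\gamma-o(1)\big)\log n.$$

On $\mathcal E$, (5.1) gives $\sum|u_j|^2=O(1)$ for these points. So (5.3) and (2.2) give $D_n\ge\max_{\mathcal P_n}M-o(\log n)$. Off $\mathcal E$, use $|M|\le2\pi n$. Letting $\gamma\to\infty$ completes the proof. ∎

## 6. Proof of Theorem 3

Since $\Lambda_n\ge3/4$, we may take $\Lambda=O(\Lambda_n)$. The upper bound then follows from Theorem 1. We will prove
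$$\mathbb E\Delta_n\ge(c-o(1))\Lambda_n-O(\sqrt{\Lambda_n}).\tag{6.1}$$
This suffices. Indeed, suppose $\mathbb E\Delta_n=o(\log n+\Lambda_n)$ along a subsequence. Then (6.1) forces $\Lambda_n=o(\log n)$ along it, and Theorem 2 gives a contradiction.

In this section put $G=(\mathrm i-W)^{-1}$, $m=n^{-1}\operatorname{Tr}G$ and $g=-\mathrm i(\sqrt5-1)/2$. Then $\|G\|\le1$, $\mathrm ig-1-g^2=0$ and $|m-g|\le\pi\Delta_n/n$. Since $\operatorname{Tr}WG=n(\mathrm im-1)$,
$$\big|\mathbb E\operatorname{Tr}WG-n\,\mathbb Em^2\big|\le C\,\mathbb E\Delta_n.\tag{6.2}$$

For a column $a$ of off-diagonal entries and an independent matrix $P$ with $\|P\|\le1$, the truncation in Lemma 3 gives $\mathbb E|a^*Pa-\operatorname{Tr}P|=O(\sqrt{n\Lambda_n})$. Schur's formula and interlacing then give
$$\max_i\mathbb E|G_{ii}-g|=O\big(\sqrt{\Lambda_n/n}+\mathbb E\Delta_n/n\big)=o(1).\tag{6.3}$$

We now expand $\mathbb E\operatorname{Tr}WG$. Comparison with the matrix in which $W_{ii}=0$ gives $|\mathbb EW_{ii}G_{ii}|\le\mathbb EW_{ii}^2$. So the diagonal contributes $O(1)$.

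For $i<j$, put $v=W_{ij}$ and $V=\begin{pmatrix}0&v\\\bar v&0\end{pmatrix}$. Let $B$ be the $\{i,j\}$ block of $G$. Let $B^0$ be the same block after setting $W_{ij}=W_{ji}=0$; it is independent of $v$. We have $\|B\|,\|B^0\|\le1$ and
$$B=B^0+B^0VB=B^0+BVB^0.\tag{6.4}$$
The pair $(i,j)$ contributes
$$\operatorname{tr}VB=\operatorname{tr}VB^0+\operatorname{tr}(VB^0)^2+\mathcal R,\qquad\mathcal R=\operatorname{tr}(VB^0)^3+\operatorname{tr}\big((VB^0)^3VB\big).\tag{6.5}$$
The first term has mean zero.

**The quadratic term.** Put $d=|B^0_{12}|+|B^0_{21}|$. From $\|B-B^0\|\le|v|$ and $\|G\|_{HS}^2\le n$, we get $\sum_{i<j}\mathbb Ed^2\le Cn$. By (6.4) and $\mathbb Ev=0$,
$$\mathbb EG_{ii}G_{jj}=\mathbb EB^0_{11}B^0_{22}+O(1/n).$$
Since $\operatorname{tr}(VB^0)^2=2|v|^2B^0_{11}B^0_{22}+O(|v|^2d^2)$, it follows that
$$\sum_{i<j}\mathbb E\operatorname{tr}(VB^0)^2=n\,\mathbb Em^2+O(1).\tag{6.6}$$

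**The remainder.** Replacing $B^0$ by $gI$ and $B$ by $B^g=g(I-gV)^{-1}$ turns $\mathcal R$ into
$$\mathcal R^g=\frac{2|g|^4|v|^4}{1+|g|^2|v|^2}\ge c\,\psi(|v|^2).$$
By (6.4),
$$B-B^g=(I+BV)(B^0-gI)(I-gV)^{-1}.$$
As $g$ is imaginary, $\|B-B^g\|\le(1+|v|)\|B^0-gI\|$. Use the second formula in (6.5) when $|v|\le1$, and the first when $|v|>1$. Since $\operatorname{tr}(VB^0)^3$ vanishes for diagonal $B^0$, this gives
$$|\mathcal R-\mathcal R^g|\le C\psi(|v|^2)\|B^0-gI\|+C|v|^3\mathbf 1_{|v|\le1}\,d.$$
We have
$$\mathbb E\psi(|v|^2)=\Lambda_n/n^2,\qquad\mathbb E|v|^3\mathbf 1_{|v|\le1}\le\sqrt{\Lambda_n}\,n^{-3/2},\qquad\sum_{i<j}\mathbb Ed\le Cn^{3/2}.$$
By (6.3) and the last of these bounds, $\sum_{i<j}\mathbb E\|B^0-gI\|=o(n^2)$. Hence
$$\operatorname{Re}\sum_{i<j}\mathbb E\mathcal R\ge(c-o(1))\Lambda_n-O(\sqrt{\Lambda_n}).$$
Together with (6.2) and (6.6), this proves (6.1). ∎
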